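# Brownian limit via controllability for a heavy disc in a planar ideal gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hard disc moving through a two-dimensional ideal gas in equilibrium converges, under diffusive rescaling, to a non-degenerate Brownian motion. The dynamics is Newtonian and includes all recollisions. The mass, radius, density and temperature are fixed, and the only hypothesis is that the disc is at least $10^5$ times as heavy as a gas particle. The proof treats a small part of the gas as a degenerate Poisson noise whose kicks serve as controls. This bounds the memory of the motion by the square of the area swept per unit time, which we show to decay logarithmically.

**Key words:** Rayleigh gas, invariance principle, Poisson noise, controllability, coupling

**MSC2020:** 82C05, 60F17, 60G55, 37A25

**Contents.** 1 Introduction · 2 Preliminaries and diffusive bounds · 3 Coupling argument and mixing · 4 Applications · A Moment estimates for the displacement · B Some results on Poisson processes

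## 1 Introduction

With the derivation of Brownian motion from Newton's laws in view, we study the planar *Rayleigh gas*: a disc of mass $M$ surrounded by point particles which do not interact with one another. We choose units in which the radius, the particle mass and the temperature equal 1. All velocities are constant between collisions. When a particle of velocity $v$ meets the disc, of velocity $V$, at the point with outer unit normal $n$, the velocities become

$$V'=V-\frac{2w}{M+1}\,n,\qquad v'=v+\frac{2Mw}{M+1}\,n,\qquad w:=(V-v)\cdot n>0. \tag{1.1}$$

A state is a pair $\omega=(V,\gamma)$, where $\gamma$ lists the positions (relative to the centre of the disc) and the velocities of the particles. Let $\varphi$ and $\varphi_M$ be the centred Gaussian densities on $\mathbf R^2$ with covariances $\mathrm{Id}$ and $M^{-1}\mathrm{Id}$. Under the equilibrium measure $\mu$ of density $\rho>0$, the velocity $V$ has density $\varphi_M$, and $\gamma$ is an independent Poisson process on $\{|x|>1\}\times\mathbf R^2$ with intensity $\nu=\rho\varphi(v)\,dx\,dv$. The initial state, drawn from $\mu$, is the only source of randomness.

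Let $X_t=\int_0^tV_s\,ds$. For an interval $I$, let $S_I$ be the set of points within distance 2 of $\{X_t:t\in I\}$. Let $\alpha(L,L')$ be the supremum of $|\mathbf P(A\cap B)-\mathbf P(A)\mathbf P(B)|$ over $A\in\sigma(V_t:t\le0)$ and $B\in\sigma(V_t:L\le t\le L')$.

**Main Theorem.** *Let $M\ge10^5$ and $\rho>0$. There is $D\in(0,\infty)$ such that $\mathbf E|X_t|^2/t\to4D$ and, as $T\to\infty$, the process $(X_{Tt}/\sqrt T)_{t\ge0}$ converges in law in $C([0,\infty);\mathbf R^2)$ to a Brownian motion with covariance $2Dt\,\mathrm{Id}$. Moreover, for $t\ge10$ and $\lambda\ge2$,*

$$\mathbf E|S_{[0,t]}|\le\frac{Ct}{\log t},\qquad \alpha(t,\lambda t)\le C_\lambda\frac{\log\log t}{(\log t)^2}. \tag{1.2}$$

Most results on this model involve a limit of the parameters in which recollisions become rare. When the mass tends to infinity and the gas is rescaled accordingly, the velocity converges to an Ornstein–Uhlenbeck process [Ho71, DGL81]. Low-density limits are studied in [BGS16, MS24, Fo26], and a mean-field limit in [BL26].

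Much less is known at fixed parameters. On the line, the invariance principle holds for equal masses [Ha65, Sp69], and diffusive bounds hold for all masses [SS86, ST86]. If a barrier confines the body, the system is Bernoulli in higher dimensions [ET90], and additive functionals satisfy central limit theorems on the line [ET92]. The open problems of the theory are surveyed in [ST87]. We know of no published invariance principle, or even diffusive upper bound, for the free disc in the plane.

The plane is a borderline case. The free trajectories that meet the disc at two times $\Delta$ apart have measure of order $\Delta^{-2}$. By this count, every dyadic time scale contributes a quantity of order one to the number of particles linking the past to the future.

Our starting point is an idea of Nersesyan and Raquépas [NR19], who build on [Sh17]: finitely many kicks of a degenerate Poisson noise can be used as controls, and solid controllability then gives a common lower bound for the laws issued from different states. Here the noise is a randomly chosen fraction of the gas. Three of its kicks expel an unwanted particle and bring the disc to a prescribed distribution (Lemma 2.3).

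We do not wait for these kicks to occur, as in a Doeblin argument. We condition on them, at times when the martingale associated with a future observable is nearly constant. This removes the influence of all but the longest recollisions. Those are counted using the area swept by the disc, and the resulting mixing estimate in turn forces that area to be $O(t/\log t)$, as for a planar random walk [DE51].

We also use forward and backward martingales [LZ88], canonical paths [DS91], and the packing argument behind the recurrence theorem of Conze and Schmidt [Co99, Sc98]. The constant $10^5$ has not been optimised, and light discs are not covered.

### Notation

Positive constants $C,c$ may depend on $M$ and $\rho$, and $a\lesssim b$ means $a\le Cb$. We write $\|\cdot\|_p$ for $L^p$ norms, $|S|$ for area, and $\varphi_1$ for the standard Gaussian density on $\mathbf R$. A *line* is a point $(x,v)$, regarded as the free trajectory $x+tv$. It *touches* a path $X$ at time $t$ if $|x+tv-X_t|\le1$. We set

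$$\kappa^\pm(\omega)=\sup_{t>0}|X_{\pm t}|/t,\qquad \kappa=\max(1,\kappa^+,\kappa^-).$$

Throughout, $M\ge10^5$.

## 2 Preliminaries and diffusive bounds

The construction of the dynamics is standard (cf. [DGL81]). Free flight and the rule (1.1) induce an invertible map on collision states which preserves the finite *flux measure*

$$\mu(d\omega)\,\rho\varphi(v)\,w_+\,dn\,dv. \tag{2.1}$$

By Poincaré recurrence, collisions do not accumulate. The suspension flow $(\omega_t)$ is thus defined almost everywhere and preserves $\mu$, and (2.1) is the mean number of collisions per unit time. Reversing all velocities preserves $\mu$ and reverses time.

Parametrise the lines that touch a given path by the data $(t,n,v)$ of their first contact. Then $\nu$ becomes $\rho\varphi(v)w_+\,dt\,dn\,dv$, restricted to the lines that have not touched the path earlier. First contacts therefore have intensity at most $C(1+|V_t|)$, and their number in an interval of length $\ell\ge1$ has $L^p$ norm at most $C_p\ell$.

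A jump from $V$ to $V'$ determines $n=(V-V')/|V-V'|$ and $w=(M+1)|V-V'|/2$. With $\theta$ the tangential component of $v$,

$$\rho\varphi(v)w\,dn\,dv=q(V,V')\varphi_1(\theta)\,dV'd\theta,\qquad q(V,V')=\tfrac14\rho(M+1)^2\varphi_1(V\cdot n-w). \tag{2.2}$$

Conservation of energy shows that $\varphi_M(V)q(V,V')$ is symmetric. The maximal ergodic inequality for $e^{M|V|^2/4}$ and formula (2.1) give, respectively,

$$\mu(\kappa^\pm>\lambda)\le2e^{-M\lambda^2/4},\qquad \mathbf P\Big(\sup_{[0,t]}|V|>\lambda\Big)\lesssim(1+t)e^{-M\lambda^2/4}. \tag{2.3}$$

The following observation, obtained by projecting on $n$, will be used repeatedly.

**(E)** Suppose that a line is at $X_0+n$ at time 0 and that $|X_t-X_0|\le\lambda t$ for $t>0$. If $v\cdot n\ge\lambda+1$, the line is at distance at least $1+t$ from $X_t$ for all $t>0$. This applies to the outgoing particle of a collision with $w\ge2\lambda+1$. The time-reversed statement holds for the incoming particle.

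The next proposition, proved in Appendix A, is the only place where $M$ has to be very large.

**Proposition 2.1.** *For all $t\ge0$, we have $\|\sup_{s\le t}|X_s|\|_6\lesssim\sqrt t$.*

Galilean invariance gives a complementary lower bound.

**Lemma 2.2.** *If $t$ is large, $|x|\le2\sqrt t$ and $R\le\sqrt t$, then $\mathbf P(|X_t-x|\le R)\ge cR^2/t$.*

*Proof.* Adding $u$ to all initial velocities changes $X_t$ into $X_t+ut$. Let $\mathcal T$ be the set of lines touching the trajectory during $[0,t]$. By (B2), on the $\sigma$-algebra generated by $V_0$ and $\gamma\cap\mathcal T$, the new law has density $e^{\Lambda(u)}$, where

$$\Lambda(u)=Mu\cdot V_0-\tfrac M2|u|^2+\sum_{\gamma\cap\mathcal T}\big(u\cdot v-\tfrac12|u|^2\big)-\int_{\mathcal T}\big(e^{u\cdot v-|u|^2/2}-1\big)\,d\nu .$$

For $|u|\le1$, we have $\Lambda(u)\ge u\cdot Z-C|u|^2Y$, with

$$Z=MV_0+\sum_{\gamma\cap\mathcal T}v-\int_{\mathcal T}v\,d\nu,\qquad Y=1+\#(\gamma\cap\mathcal T)+\int_{\mathcal T}e^{2|v|}\,d\nu .$$

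Since $\mathbf E|Z|^2+\mathbf EY\lesssim t$, there is $A$ such that the event $\{|X_t|\le(A-3)\sqrt t,\ |Z|\le A\sqrt t,\ Y\le At\}$ has probability at least $1/2$. On it, $\Lambda(u)\ge-C$ for all $|u|\le A/\sqrt t$. Now integrate

$$\mathbf P(|X_t-x|\le R)=\mathbf E\big[e^{\Lambda(u)}\mathbf 1\{|X_t-x-ut|\le R\}\big]$$

over $|u|\le A/\sqrt t$. On the above event, the indicator equals 1 on a disc of area $\pi R^2/t^2$. ∎

We turn to controllability. Fix a unit vector $e$. For $0<h\le e^{-100}$, put

$$k=\sqrt{\log(1/h)},\qquad\mathcal Y=\{(y,U):|y-2khe|\le kh/10,\ |U|\le1\}.$$

**Lemma 2.3.** *Suppose that at time 0 the disc is at the origin with speed at most $k$. Suppose that the gas is either empty or consists of one particle of speed at most $k$, which touches the disc and is not approaching it. There is a probability measure $\pi$ on triples of lines, with density at most $h^{-C}$ with respect to $\nu^{\otimes3}$, such that adding three particles drawn from $\pi$ has the following effect on $(0,h]$:*

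1. *the speed of the disc stays below $11k$, and each added particle collides exactly once, with $w\ge22k+1$;*
2. *the original particle, if present, collides exactly once and leaves with normal velocity at least $12k$;*
3. *$(X_h,V_h)$ is uniformly distributed on $\mathcal Y$.*

*Proof.* Let $n$ be the position of the particle, or $n=e$ if there is none. Choose independently and uniformly

$$t_1\in[0,\tfrac h{100}],\quad t_2\in[\tfrac h{50},\tfrac h{25}],\quad t_3\in[\tfrac h2,\tfrac{3h}4],\quad W_1\in B(10kn,k),\quad(y,W_3)\in\mathcal Y,$$

and tangential velocities $\theta_1,\theta_2,\theta_3\in[0,1]$. At time $t_i$, a kick will set the velocity of the disc to $W_i$.

*Step 1: Expelling the particle.* At time $t_1$, its relative position is within $kh/50$ of $n$. Its relative velocity then has $n$-component at most $-8k$ and norm at most $12k$. It is therefore hit before time $h/50$, at a normal $n'$ with $|n'-n|\le kh$. This collision has $w\ge7k$, lowers the speed of the disc, and leaves the disc with $V'\cdot n'\ge8k$. Hence $v'\cdot n'=V'\cdot n'+w\ge15k$.

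*Step 2: Reaching the target.* Define $W_2$ by

$$X_{t_2}+(t_3-t_2)W_2+(h-t_3)W_3=y.$$

Since $|X_{t_2}|\le0.44kh$ and $k\ge10$, we have $1.9k\le|W_2|\le5.7k$. Each of the three kicks thus changes the velocity by at least $k$, so that $w\ge(M+1)k/2$. By (E), there are no further contacts.

*Step 3: Density.* Given the other parameters, $W_2$ is uniform on a disc of radius at least $k/10$. By (2.2), the measure $\nu$ for the $i$-th line is $q\,\varphi_1(\theta_i)\,dt_i\,dW_i\,d\theta_i$. On the ranges above, $q\ge ce^{-Ck^2}=ch^C$. The bound on the density follows. ∎

## 3 Coupling argument and mixing

Let $\mathcal H$ be a real separable Hilbert space on which $\mathbf R^2$ acts by isometries $U_y$. We consider observables

$$F=\Psi(X|_{[L,L']}),\qquad\|\Psi\|\le1,\qquad\Psi(\,\cdot+y)=U_y\Psi(\cdot).$$

Two cases are needed: real functions of the increments, with $U_y=\mathrm{Id}$, and indicator functions of $S_{[L,L']}$ in $L^2(\mathbf R^2)$.

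We first show that, at most times, the conditional expectation of $F$ is insensitive to the velocity of the disc and to the particle that has just hit it. We then deduce a covariance estimate, and apply that estimate to the swept area.

### 3.1 Coupling over a short time interval

Declare each particle *hidden* with probability $h$, independently, and *visible* otherwise. The marked system is stationary. Let $\mathcal G_t$ be generated by $V_0$, the visible particles, and the hidden particles that collide during $[0,t]$. Put $m_t=\mathbf E[F|\mathcal G_t]$.

Let $\tau\le L-h$ be a stopping time. Let $\gamma^\circ$ be the configuration at time $\tau$, without the particle colliding at that time if there is one. Let $\mathcal N$ be the event that some particle of $\gamma^\circ$, moving freely, comes within distance $1+12kh$ of $X_\tau$ during $[\tau,\tau+h]$.

Outside $\mathcal N$, for $(y,U)\in\mathcal Y$, restart the dynamics at time $\tau+h$ with the disc at $X_\tau+y$, with velocity $U$, among the freely transported particles of $\gamma^\circ$. Let $F^\sharp_\tau$ be the average over $\mathcal Y$ of the resulting values of $\Psi$. Let $b^\sharp_\tau$ be the proportion of restarted states with $\kappa^+>k$. On $\mathcal N$, put $F_\tau^\sharp=0$ and $b^\sharp_\tau=1$. Both quantities depend only on $\tau$, $X_\tau$ and $\gamma^\circ$.

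Finally, let $\Gamma_\tau\in\mathcal G_\tau$ be the event that:

- (a) just after $\tau$, the disc and the colliding particle have speeds at most $k$;
- (b) $|X_\tau-X_t|\le k(\tau-t)$ for $0\le t\le\tau$;
- (c) there is no collision in $[\tau-h,\tau)\cap[0,\infty)$.

Put $b_\tau=b_\tau^\sharp+\mathbf 1_{\Gamma_\tau^c}$, and define $b'_\tau\ge b_\tau$ in the same way with $k/5$ in place of $k$ in (a) and (b). At a deterministic time,

$$\|b'_t\|_2\lesssim h^{1/4}. \tag{3.1}$$

Indeed, $\mathbf P(\mathcal N)\lesssim kh$, and $\Gamma_t$ is handled by (2.1) and (2.3). To treat $b_t^\sharp$, complete $\gamma^\circ$ by an independent Poisson process inside the disc, which is empty with probability $e^{-\pi\rho}$. The completed process is invariant under translations and free transport. Hence the law of the restarted state is at most $C\mu$, and (2.3) applies.

**Lemma 3.1.** *We have*

$$\big\|\mathbf E[F-F^\sharp_\tau|\mathcal G_\tau]\big\|\le h^{-C}\mathbf 1_{\Gamma_\tau}\mathbf E\big[\|m_{\tau+h}-m_\tau\|\,\big|\,\mathcal G_\tau\big]+C\,\mathbf E[b_\tau|\mathcal G_\tau].$$

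*Proof.* We may work on $\Gamma_\tau$. Apply Lemma 2.3 at time $\tau$. By (b) and (E), the three lines have not touched the trajectory during $[0,\tau]$. Given $\mathcal G_\tau$, the hidden particles on such lines form a Poisson process of intensity $h\nu$.

Define $Z$ as follows. If the collisions in $(\tau,\tau+h]$ are exactly those prescribed by Lemma 2.3 for a triple $\beta$ of hidden particles, $Z$ is the density of $\pi$ with respect to $(h\nu)^{\otimes3}$ at $\beta$. Otherwise $Z=0$. Then $Z$ is $\mathcal G_{\tau+h}$-measurable and $0\le Z\le h^{-C}$. By the Mecke formula (B1),

$$\mathbf E[Z(m_{\tau+h}-m_\tau)|\mathcal G_\tau]=\mathbf E[Z(F-m_\tau)|\mathcal G_\tau]=\mathbf E\Big[\int\big(F(\omega+\beta)-m_\tau\big)\mathbf 1_{\mathcal C_\beta}\,\pi(d\beta)\,\Big|\,\mathcal G_\tau\Big],$$

where $\mathcal C_\beta\supset\mathcal N^c$ is the event that no particle of $\gamma^\circ$ touches the prescribed path.

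Outside $\mathcal N$, suppose that the restarted state corresponding to $\beta$ has $\kappa^+\le k$. By (E), neither the three added particles nor the expelled one ever returns. The trajectory after time $\tau+h$ is then the restarted one. By part 3 of Lemma 2.3, the right-hand side above differs from $\mathbf E[F^\sharp_\tau|\mathcal G_\tau]-m_\tau$ by at most $C\,\mathbf E[b^\sharp_\tau|\mathcal G_\tau]$. ∎

### 3.2 A covariance estimate

Consider any two coupled states, each of law $\mu$. Let $X^-$ be the backward trajectory of the first and $X^+$ the forward trajectory of the second, both issued from the origin. For $T\ge1$, let $\mathcal T^-$ be the set of lines touching $X^-$ during $[-T,0]$. Let $o(t)\,dt$ be the measure of the lines in $\mathcal T^-$ whose first contact with $X^+$ occurs in $dt$. Define

$$\mathcal O(T,a,b)=\sup\mathbf E\int_a^bo(t)\,dt,$$

the supremum being over all couplings.

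**Lemma 3.2.** *We have $\|o(t)\|_2\lesssim\min\{(1+t)^{-1},T(1+t)^{-2}\}$. If only lines with $|v|>k/5$ are counted, the bound gains a factor $e^{-k^2/100}$.*

*Proof.* Let $A_i$ be one plus the length of $X^-$ on $[-i,-i+1]$. A line of speed in $[j-1,j]$ that touches this piece lies within $A_i+j$ of $X^-_{-i}$ at time $-i$. If its position at time $t$ is fixed, its velocity lies in a disc of radius $(A_i+j)/(t+i)$. Summing over $j$ against the Gaussian weight gives

$$o(t)\lesssim(1+|V_t|)\sum_{1\le i\le\lceil T\rceil}A_i^2(t+i)^{-2}.$$

The moments of $A_i$ and $V_t$ are bounded by stationarity. The restriction $|v|>k/5$ removes the terms with $j<k/5$. ∎

Put $F_s=U_{-X_s}F$, which is a function of $\omega_s$. Write $\operatorname{Cov}(G,F)=\mathbf E\langle G,F\rangle-\langle\mathbf EG,\mathbf EF\rangle$.

**Proposition 3.3.** *Let $G_s$ be $\mathcal H$-valued functions of $(X_{s-t}-X_s)_{0\le t\le T}$ with $\|G_s\|\le1$. For $1/L\le\varepsilon\le1/8$,*

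$$\frac2L\int_0^{L/2}|\operatorname{Cov}(G_s,F_s)|\,ds\le C\varepsilon^c+4\,\mathcal O(T,\varepsilon L,L'). \tag{3.2}$$

*Proof. Step 1: Decomposition.* Write $\omega_s=(V,\gamma)$. Conditioning on $V$ and applying (B3) gives

$$\operatorname{Cov}(G_s,F_s)=\operatorname{Cov}\big(\mathbf E[G_s|V],\mathbf E[F_s|V]\big)+\int_0^1dp\int\nu(dz)\,\mathbf E\big\langle D_zG_s(V,\gamma_p),D_zF_s(V,\gamma)\big\rangle. \tag{3.3}$$

Take $X^-$ from $(V,\gamma_p)$ and $X^+$ from $(V,\gamma)$. Let $\tau_z$ be the time of first contact of $z$ with $X^+$. The integrand vanishes unless $z\in\mathcal T^-$ and $\tau_z\le L'$. Hence the lines with $\tau_z\ge\varepsilon L$ contribute at most $4\,\mathcal O(T,\varepsilon L,L')$.

Split the remaining lines according to the interval $I$ containing $\tau_z$. Here $I=[0,1)$, for which we put $\ell=1$, or $I$ is the part below $\varepsilon L$ of $[\ell,2\ell)$, with $\ell$ dyadic. We claim that, for every $h\le e^{-100}$, the contribution of $I$ averaged over $s$ is at most

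$$Ch^{1/100}+h^{-C}(\ell/L)^{1/2}. \tag{3.4}$$

By Lemma 3.2, it is also $O(1)$. Choosing $h$ to be a small power of $\ell/L$ bounds it by $C(\ell/L)^c$, and these bounds sum to $C\varepsilon^c$.

*Step 2: The velocity.* The variable $U_{-X_s}F^\sharp_s$ is independent of $V$. By Lemma 3.1 and (3.1), the first term in (3.3) is at most $h^{-C}\|m_{s+h}-m_s\|_2+Ch^{1/4}$. Martingale increments are orthogonal and $\|F\|\le1$, so its average over $s$ is $O(L^{-c})$ for a suitable $h$.

*Step 3: Martingale terms.* We now prove (3.4). The values $p>1-h$ contribute $O(h)$ by Lemma 3.2. For $p\le1-h$, we can construct $\gamma_p$ from the visible particles and independent randomness, which we add to the filtration. Set

$$W_z=D_zG_s(V,\gamma_p)\mathbf 1\{\tau_z\in I\},\qquad\|W_z\|\le2\cdot\mathbf 1\{z\in\mathcal T^-\}.$$

The systems with and without $z$ have the same value $F^\sharp$ of $U_{-X_s}F^\sharp_{s+\tau_z}$. It therefore suffices to bound

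$$T_0=\int\nu(dz)\,\mathbf E\langle W_z,F_s(\omega_s)-F^\sharp\rangle,\qquad T_1=\int\nu(dz)\,\mathbf E\langle W_z,F_s(\omega_s+z)-F^\sharp\rangle .$$

By (B1), $(1-h)T_1$ is the expectation of a sum over the visible particles $z$ of the stationary system at time $s$. In both $T_0$ and this sum, $s+\tau_z$ is a stopping time at which $W_z$ is known. Thus Lemma 3.1 applies to each term.

Let $Q=\mathbf E\|m_{s+2\ell+1}-m_s\|^2$. Its average over $s$ is $O(\ell/L)$. We apply the Cauchy–Schwarz inequality to the martingale terms, using $\mathbf E\int_Io\lesssim1$ for one factor. For $T_0$, the square of the other factor is at most

$$Ck\int_I\mathbf E\|m_{s+t+h}-m_{s+t}\|^2\,dt\le CkhQ.$$

For $T_1$, it is the expected sum of $\mathbf 1_{\Gamma_\tau}\|m_{\tau+h}-m_\tau\|^2$ over collision times $\tau\in s+I$. By (c), the intervals that contribute are disjoint, so this is at most $Q$. We obtain the second term in (3.4).

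*Step 4: Error terms.* For $T_0$, the error is at most $C\int_I\|o(t)\|_2\|b_{s+t}\|_2\,dt\lesssim h^{1/4}$.

For $T_1$, note that adding $z$ may change the trajectory before time $s$. Let $E$ be the event that the system containing $z$ satisfies

$$|X_s-X_{s-u}|>ku+\tfrac k2\inf I\quad\text{for some }u>0.$$

The two systems agree on $[s,s+\tau_z)$. If $V$ and $v$ both have norm at most $k/5$, then (1.1) gives outgoing speeds at most $k$. Therefore

$$b_{s+\tau_z}(\text{with }z)\le b'_{s+\tau_z}(\text{without }z)+\mathbf 1\{|v|>k/5\}+\mathbf 1\{\tau_z<h\}+\mathbf 1_E .$$

The first three terms contribute $O(h^{1/100})$, by (3.1) and Lemma 3.2.

In the stationary system, $\mathbf P(E)\le2h^{M/4}$ by (2.3), and $\mathbf P(E)\lesssim\ell^{-3}$ by Proposition 2.1. Hence $\mathbf P(E)\lesssim\ell^{-2}h^2$. The number of first contacts in $s+I$ has $L^2$ norm $O(\ell)$. By (B1) and the Cauchy–Schwarz inequality, the last term contributes $O(h)$. ∎

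### 3.3 The area swept by the disc

Put $r(t)=\mathbf E|S_{[0,t]}|/t$ and $r_j=r(2^j)$. The area is subadditive, so $r_j$ decreases to a limit $r_\infty\geq0$. Since $|S_{[0,t]}|\le4\pi+4\int_0^t|V|$, the moments of $|S_{[0,t]}|/t$ are bounded for $t\ge1$.

**Lemma 3.4.** *For $1\le u\le t$, we have $\big\|(|S_{[0,t]}|/t-r(u))_+\big\|_2\lesssim(u/t)^c$.*

*Proof.* Let $\xi_s=|S_{[s,s+u]}|/u$. Covering $[0,t]$ by intervals of length $u$ and averaging over their offset gives $|S_{[0,t]}|\le\int_{-u}^t\xi_s\,ds$.

For $L\ge64u$, apply (3.2) to $G_s=(\xi_{s-u}\wedge A)/A$ and $F=(\xi_L\wedge A)/A$, with $T=u$ and $\varepsilon=(u/L)^{1/2}$. Lemma 3.2 gives $\mathcal O\lesssim\varepsilon$. Take $A$ to be a small power of $L/u$. The average of $|\operatorname{Cov}(\xi_0,\xi_{u+s})|$ over $s\in[L/2,L]$ is then $O((u/L)^c)$. Summing over dyadic $L$ shows that $t^{-1}\int_{-u}^t\xi_s\,ds$ has variance $O((u/t)^c)$. Its mean is $(1+u/t)r(u)$. ∎

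Set $\varrho_j=r_{\lfloor j/8\rfloor}+1/j$.

**Lemma 3.5.** *If $L=2^j$ and $L'\le\lambda L$, then the left-hand side of (3.2) is at most $C_\lambda\varrho_j^2\log(2+1/\varrho_j)$, uniformly in $T$.*

*Proof.* We may assume that $j$ is large. Let $\varepsilon=\min(1/8,\varrho_j^{2/c})$, with $c$ as in (3.2). Then $\varepsilon\ge L^{-1/8}$. Cut time into intervals of length $u=2^{\lfloor j/4\rfloor}$.

Consider first the lines with $|v|\le1/u$. If such a line touches a trajectory during one of these intervals, it lies in the corresponding set $S$ at the beginning of the interval. The map sending a line to its positions at two times $\Delta$ apart has Jacobian $\Delta^2$. Thus the slow lines touching $X^-$ in its $i$-th interval and $X^+$ in its $i'$-th interval have measure at most

$$C\,|S^-_i|\,|S^+_{i'}|\,u^{-2}(i+i')^{-2}.$$

By Lemma 3.4 and the Cauchy–Schwarz inequality, $\mathbf E|S_i^-||S^+_{i'}|\lesssim\varrho_j^2u^2$. Summing over $i\ge1$ and $\lfloor\varepsilon L/u\rfloor\le i'\le\lambda L/u$ gives $C\varrho_j^2\log(\lambda/\varepsilon)$.

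A line with $|v|>1/u\ge L^{-1/4}$ can contribute only if, for some $t\ge\varepsilon L$, one of the two trajectories leaves $B(0,tL^{-1/4}/4)$ within time $t$. By Proposition 2.1, this has probability $O(L^{-9/8})$. By Lemma 3.2, these lines contribute at most $CL^{-1/2}\log(\lambda/\varepsilon)$. It remains to apply (3.2). ∎

**Lemma 3.6.** *We have $r_\infty=0$.*

*Proof.* Lemma 3.4, with $u=2^{\lfloor j/2\rfloor}$ and $t=2^j$, implies that $|S_{[0,t]}|/t\to r_\infty$ in $L^1$ along dyadic times. Let $N$ and $t=\delta N$ be dyadic, let $R=\eta\sqrt N$, and put $S_i=S_{[it,(i+1)t]}$ for $0\le i<1/\delta$. Counting multiplicities gives

$$\sum_i|S_i|\,\mathbf 1\{S_i\subset B(0,2R)\}\le4\pi R^2+\sum_i|S_i|-|S_{[0,N]}|.$$

The last difference has expectation $N(r(t)-r(N))$, which is $o(N)$ for fixed $\delta$. Moreover,

$$\mathbf P\big(S_i\subset B(0,2R)\big)\ge\mathbf P(|X_{it}|\le R)-C(\delta/\eta^2)^3$$

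for large $N$, and Lemma 2.2 gives $\mathbf P(|X_{it}|\le R)\ge cR^2/(it)$ when $it\ge R^2$. Take expectations, divide by $N$, and let $N\to\infty$ and then $\delta\to0$. We obtain $c\,r_\infty\eta^2\log(1/\eta^2)\le4\pi\eta^2$ for every $\eta\in(0,1)$. ∎

**Proposition 3.7.** *We have $r_j\lesssim1/j$.*

*Proof. Step 1: A recursion.* We claim that, for all large $j$,

$$r_j\ge\varrho_j/20\quad\Longrightarrow\quad r_{j+2}\le r_j-c\,r_j^2. \tag{3.5}$$

Let $L=2^j$, $L'=2L$ and $\mathcal H=L^2(\mathbf R^2)$. For a path whose 2-neighbourhood is $S$, put

$$\Psi=(2\varrho_jL)^{-1/2}\,\mathbf 1_S\,\mathbf 1\{|S|\le2\varrho_jL\}.$$

Let $G_s$ be the average over $a\in[L/2,L]$ of $\Psi\big((X_{s-t}-X_s)_{a\le t\le a+L}\big)$. By reversibility, $\mathbf EG_s$ equals the average of $\mathbf EF_{s'}$ over $s'\in[0,L/2]$. Write this common value as $(2\varrho_jL)^{-1/2}f$. Lemma 3.5 and stationarity give

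$$\mathbf E\,|S_{[-2L,0]}\cap S_{[0,2L]}|\ge\|f\|^2-CL\varrho_j^3\log(2+1/\varrho_j). \tag{3.6}$$

By Lemma 3.4 and Proposition 2.1,

$$\int_{B(0,A\sqrt L)}f\ge L\big(r_j-C2^{-cj}-C\varrho_jA^{-6}\big).$$

If $r_j\ge\varrho_j/20$, this is at least $Lr_j/2$ for a fixed large $A$ and all large $j$. Hence $\|f\|^2\ge Lr_j^2/(4\pi A^2)$. Since $\varrho_j\to0$ by Lemma 3.6, the error in (3.6) is negligible. The left-hand side of (3.6) equals $4L(r_{j+1}-r_{j+2})$, and (3.5) follows.

*Step 2: Induction.* Let (3.5) hold for $j\ge j_0\ge72$. Choose $K\ge\max(1,6/c)$ such that $r_i\le K/i$ for $1\le i\le j_0+1$. Suppose that this bound holds for $i\le j+1$, where $j\ge j_0$. If $r_j\le K/(j+2)$, it also holds for $i=j+2$. Otherwise $\varrho_j\le10K/j\le20r_j$, and (3.5) gives

$$r_{j+2}\le\frac Kj-\frac{cK^2}{(j+2)^2}\le\frac K{j+2}.\qquad∎$$

### 3.4 Concluding the proof of the Main Theorem

Proposition 3.7 gives the first bound in (1.2), and also $\varrho_j\lesssim1/j$. For the second, apply Lemma 3.5 to indicator functions, with $G_s$ the same function of $(V_t)_{-T_0\le t\le0}$ for all $s$. Then let $T_0\to\infty$.

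Put $v(t)=\mathbf E|X_t|^2$, and let $t,t'\le T$. Davydov's inequality [Da68] bounds a covariance by $C\alpha^{2/3}$ times the product of the $L^6$ norms. Splitting $[0,t']$ dyadically, we obtain

$$|v(t+t')-v(t)-v(t')|\lesssim\sqrt T+\sum_{2^j\le T}\alpha(2^j,2^{j+1})^{2/3}\sqrt{2^jT}\lesssim\frac T{(\log T)^{5/4}}.$$

By [dBE52], a nonnegative sequence that is subadditive up to an increasing error $g$ with $\sum g(n)/n^2<\infty$ has a finite limiting slope. Hence $v(t)/t$ converges; call the limit $4D$. Lemma 2.2, with $|x|=2\sqrt t$ and $R=\sqrt t$, shows that $D>0$.

The rescaled processes are tight by Proposition 2.1 and Kolmogorov's criterion. Any limit is continuous, centred, and has stationary increments. By (1.2), its increment over an interval is independent of its past up to any strictly earlier time. By continuity, its increments are independent. It is therefore a Brownian motion. Uniform integrability and rotation invariance identify its covariance as $2Dt\,\mathrm{Id}$. ∎

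## 4 Applications

**Corollary 4.1.** *The diffusion constant is given by the Green–Kubo formula*

$$D=\lim_{t\to\infty}\frac12\int_0^t\Big(1-\frac st\Big)\mathbf E[V_0\cdot V_s]\,ds,$$

*and the disc is recurrent: $\liminf_{t\to\infty}|X_t|=0$ almost surely.*

*Proof.* The formula restates $v(t)/t\to4D$. The proof of Lemma 3.4 applies to any bounded function of the velocity over a bounded time interval. It shows that $(V_t)$ is weakly mixing, so that the increments of $X$ over unit intervals are ergodic. A planar walk with stationary ergodic increments that satisfies the central limit theorem with normalisation $\sqrt n$ is recurrent [Co99, Sc98]. ∎

## A Moment estimates for the displacement

We prove Proposition 2.1 by writing $X_t$ as a combination of forward and backward compensated sums, over collisions with particles that touch the disc only once. For a function $a(V,V',\gamma)$, norms refer to the measure $\mu(dV,d\gamma)\,q(V,V')\,dV'$. Put $g_a(V,\gamma)=\int a\,q\,dV'$ and

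$$\delta_t(a)=\sum a(V^-,V^+,\gamma^\circ)-\int_0^tg_a(\omega_s)\,ds,\qquad\delta^*_t(a)=\sum a(V^+,V^-,\gamma^\circ)-\int_0^tg_a(\omega_s)\,ds.$$

The sums run over the collisions in $(0,t]$, with $V^\mp$ the velocities before and after, and $\gamma^\circ$ the other particles. If $a$ is antisymmetric in $(V,V')$, then

$$-2\int_0^tg_a(\omega_s)\,ds=\delta_t(a)+\delta^*_t(a). \tag{A.1}$$

Let $\chi^\pm=\mathbf 1\{w(V,V')\ge2\kappa^\pm(V,\gamma)+1\}$.

**Lemma A.1.** *If $a$ depends on $\gamma$ only through the particles within distance $R\in\mathbf N$ of the centre, then, for $p\ge2$ and $t\ge1$,*

$$\|\delta_t(a\chi^-)\|_p+\|\delta_t^*(a\chi^+)\|_p\le C_p\sqrt{Rt}\,\|a\|_{2p}.$$

*Proof.* By reversibility, it suffices to treat $\delta_t$. By (E), a collision with $\chi^-=1$ is a first contact, and the particle was at distance at least $1+u$ from the centre at time $u$ before it. Removing this particle does not change the past.

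If $N$ counts the first contacts in a unit interval, then $(\sum|a\chi^-|)^p\le N^{p-1/2}(\sum|a|^{2p})^{1/2}$. By (2.1) and Hölder's inequality, the increment of $\delta$ over at most one unit of time has $L^p$ norm at most $C_p\|a\|_{2p}$. This settles the case $t\le R$.

Let $\mathcal F_s$ be generated by $V_s$ and the particles that have been within distance $R$ at some time up to $s$. The increment of $\delta$ over $(s,s+R]$ is $\mathcal F_{s+R}$-measurable. The particles whose collisions contribute to it are unexplored at time $s-R$. By (B1), (B2) and the first-contact parametrisation, its conditional expectation given $\mathcal F_{s-R}$ is zero. The even and the odd blocks of length $R$ thus form two sequences of martingale differences, each term having norm at most $C_pR\|a\|_{2p}$. Burkholder's inequality concludes the proof. ∎

To solve $g_a=V$, we use random paths in velocity space. Let $\xi,\eta$ be independent with density $\varphi_M$. For $j\ge1$, put $N_j=2\lceil Mj\rceil$. On the event $|\xi|,|\eta|\le j$, define the *path of level $j$* by $z_0=\xi$, $z_{N_j}=\eta$ and

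$$z_i=\xi+\frac i{N_j}(\eta-\xi)+\frac{\zeta_i+10j\,e\,\mathbf 1\{i\text{ odd}\}}M\qquad(0<i<N_j),$$

where the $\zeta_i$ are independent and uniform in the unit disc. Its steps have length between $7j/M$ and $13j/M$. Hence $3j\le w\le7j$ along the path, and $|z_i|\le2j$.

Each convex combination of $\xi$ and $\eta$ has density at most $2\varphi_M$, and $z_i$ differs from one by at most $11j/M$. So $z_i$ has density at most $2e^{22j^2}\varphi_M$. In each step, one endpoint has conditional density at most $M^2/\pi$ given the other, and $q\ge ce^{-41j^2}$ by (2.2). The law of a step therefore has density at most $Ce^{63j^2}$ with respect to $\varphi_Mq\,dV\,dV'$.

For an event $B\subset\{|\xi|,|\eta|\le j\}$, let $a[j,B]$ be the density, with respect to this last measure, of

$$\mathbf E\Big[\mathbf 1_B\,\xi\sum_i\big(\delta_{(z_i,z_{i+1})}-\delta_{(z_{i+1},z_i)}\big)\Big].$$

It is antisymmetric. Since the sum telescopes in the first marginal,

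$$|a[j,B]|\lesssim e^{64j^2},\qquad\|a[j,B]\|_1\lesssim j^2\,\mathbf P(B),\qquad g_{a[j,B]}\,\varphi_M\,dV=\mathbf E[\mathbf 1_B\,\xi(\delta_\xi-\delta_\eta)]. \tag{A.2}$$

**Lemma A.2.** *Let $\tilde\gamma$ be obtained from $\gamma$ by resampling the particles at distance greater than $R$. Then $\mathbf P(\kappa(V,\gamma)\ne\kappa(V,\tilde\gamma))\lesssim R^{-24}$.*

*Proof.* For large $t$, take $j=\frac1{16}\sqrt{\log t}$ and $a=a[j,\{|\xi|,|\eta|\le j\}]$. Then $|a|\lesssim t^{1/4}$ and $g_a=\mathbf P(|\eta|\le j)\,V\mathbf 1\{|V|\le j\}$.

By (2.3), outside an event of probability $O(t^{1-M/1024})$, the three quantities $\sup_{[0,t]}|V|$, $\kappa^-(\omega_0)$ and $\kappa^+(\omega_t)$ are at most $j$. In that case $\kappa^\pm(\omega_s)\le j$ on $[0,t]$, and the factors $\chi^\mp$ may be inserted in (A.1). Lemma A.1, with $R=1$ and $p=200$, gives $\mathbf P(|X_t|>t/2)\lesssim t^{-50}$. Summing over integer times and using (2.3), we find

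$$\mathbf P\Big(\sup_{|t|\ge\sqrt R}|X_t|/|t|>1\Big)\lesssim R^{-24}.$$

A particle initially beyond distance $R$ reaches the disc within time $\sqrt R$ with probability $O(e^{-cR})$, by (2.3) and the Gaussian tail of $\varphi$. Outside these events, taken for both configurations, the trajectories agree for $|t|\le\sqrt R$ and have the same $\kappa$. ∎

*Proof of Proposition 2.1.* Take the paths independent of $\gamma$. Let $J=J(\gamma)$ be the least integer $j$ for which the path of level $j$ is defined and all its vertices satisfy $\kappa(z_i,\gamma)\le j$. By (2.3) and the density bound for the vertices, $\mathbf P(J>j)\lesssim e^{-Mj^2/5}$.

For each $\gamma$, put $a=\sum_ja[j,\{J=j\}]$. Then $g_a=V$ by (A.2), since $\xi$ is centred and independent of $\eta$. By construction, $a=a\chi^-=a\chi^+$. Interpolating the first two bounds in (A.2) gives $\|a\|_{12}<\infty$.

By Lemma A.2, the events $\{J(\gamma)=j\}$ and $\{J(\tilde\gamma)=j\}$ differ by a set of probability at most

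$$C\min\big(e^{23j^2}R^{-24},\,e^{-M(j-1)^2/5}\big)\lesssim e^{12j^2-M(j-1)^2/10}R^{-12}.$$

The same interpolation yields

$$\|a(\gamma)-a(\tilde\gamma)\|_{12}\lesssim R^{-1}\sum_{j\geq1}\exp\Big(\frac{717j^2-M(j-1)^2/10}{12}\Big)\lesssim R^{-1}.$$

Let $a_R$ be the average of $a$ over the particles at distance greater than $R$. Then $\|a-a_R\|_{12}\lesssim R^{-1}$. Apply Lemma A.1, with $p=6$, to each term of $a=a_1+\sum_{R\text{ dyadic}}(a_{2R}-a_R)$. By (A.1),

$$\|X_t\|_6\lesssim\sqrt t\sum_{R\text{ dyadic}}R^{-1/2}\lesssim\sqrt t\qquad(t\ge1).$$

For $t\le1$, we have $\|X_t\|_6\le t\|V_0\|_6$. Dyadic chaining gives the bound on the supremum. ∎

## B Some results on Poisson processes

Let $\gamma$ be a Poisson process with $\sigma$-finite intensity $\nu$.

**(B1) Mecke formula** [LP18, Ch. 4]. For $H\ge0$,

$$\mathbf E\sum_{z\in\gamma}H(z,\gamma)=\int\mathbf EH(z,\gamma+z)\,\nu(dz).$$

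The analogous identity holds for tuples of distinct points.

**(B2) Stopping sets** [Zu99, LPY23]. Let $\mathcal T$ be a stopping set, that is, a random set determined by the points of $\gamma$ it contains and by data independent of $\gamma$. Conditionally on these points and data, the restriction of $\gamma$ to the complement of $\mathcal T$ is Poisson with intensity $\nu$. Suppose that $f>0$ and that $\int_{\mathcal T}(1+f)\,d\nu$ is almost surely finite under both intensities $\nu$ and $f\nu$. Replacing $\nu$ by $f\nu$ then multiplies the law of $\gamma\cap\mathcal T$ by

$$\prod_{z\in\gamma\cap\mathcal T}f(z)\,\exp\Big(-\int_{\mathcal T}(f-1)\,d\nu\Big).$$

The lines that touch the disc, or come within a given distance of its centre, before a stopping time form a stopping set. Indeed, the other particles have not influenced the trajectory.

**(B3) Covariance identity** [LP18, Ch. 20]. Put $D_zF(\gamma)=F(\gamma+z)-F(\gamma)$. Let $\gamma_p$ be obtained by keeping each point of $\gamma$ with probability $p$ and adding an independent Poisson process of intensity $(1-p)\nu$. If $F,G$ are bounded and $DF,DG\in L^2(\mathbf P\otimes\nu)$, then

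$$\operatorname{Cov}(G,F)=\int_0^1dp\int\mathbf E\big[D_zG(\gamma_p)\,D_zF(\gamma)\big]\,\nu(dz).$$

The Hilbert-valued version follows by expanding in a basis. In Section 3, the integrability condition holds because the lines touching a finite piece of trajectory have finite expected measure.

## References

[BGS16] T. Bodineau, I. Gallagher, L. Saint-Raymond. The Brownian motion as the limit of a deterministic system of hard-spheres. *Invent. Math.* 203 (2016).

[BL26] T. Bodineau, P. Le Bris. Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas. arXiv:2602.16440.

[Co99] J.-P. Conze. Sur un critère de récurrence en dimension 2 pour les marches stationnaires, applications. *Ergodic Theory Dynam. Systems* 19 (1999).

[Da68] Yu. A. Davydov. Convergence of distributions generated by stationary stochastic processes. *Theory Probab. Appl.* 13 (1968).

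[dBE52] N. G. de Bruijn, P. Erdős. Some linear and some quadratic recursion formulas II. *Indag. Math.* 14 (1952).

[DE51] A. Dvoretzky, P. Erdős. Some problems on random walk in space. *Proc. Second Berkeley Symposium* (1951).

[DGL81] D. Dürr, S. Goldstein, J. L. Lebowitz. A mechanical model of Brownian motion. *Commun. Math. Phys.* 78 (1981).

[DS91] P. Diaconis, D. Stroock. Geometric bounds for eigenvalues of Markov chains. *Ann. Appl. Probab.* 1 (1991).

[ET90] L. Erdős, D. Q. Tuyen. Ergodic properties of the multidimensional Rayleigh gas with a semipermeable barrier. *J. Stat. Phys.* 59 (1990).

[ET92] L. Erdős, D. Q. Tuyen. Central limit theorems for the one-dimensional Rayleigh gas with semipermeable barriers. *Commun. Math. Phys.* 143 (1992).

[Fo26] F. Fougères. About a nonideal Rayleigh gas mixture model. arXiv:2605.19694.

[Ha65] T. E. Harris. Diffusion with "collisions" between particles. *J. Appl. Probab.* 2 (1965).

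[Ho71] R. Holley. The motion of a heavy particle in an infinite one dimensional gas of hard spheres. *Z. Wahrsch. Verw. Gebiete* 17 (1971).

[LP18] G. Last, M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2018.

[LPY23] G. Last, G. Peccati, D. Yogeshwaran. Phase transitions and noise sensitivity on the Poisson space via stopping sets and decision trees. *Random Structures Algorithms* 63 (2023).

[LZ88] T. Lyons, W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158 (1988).

[MS24] K. Matthies, T. Syntaka. Derivation of kinetic and diffusion equations from a hard-sphere Rayleigh gas using collision trees and semigroups. arXiv:2405.04449.

[NR19] V. Nersesyan, R. Raquépas. Exponential mixing under controllability conditions for SDEs driven by a degenerate Poisson noise. arXiv:1903.08089.

[Sc98] K. Schmidt. On joint recurrence. *C. R. Acad. Sci. Paris* 327 (1998).

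[Sh17] A. Shirikyan. Controllability implies mixing. I. Convergence in the total variation metric. *Uspekhi Mat. Nauk* 72 (2017).

[Sp69] F. Spitzer. Uniform motion with elastic collision of an infinite particle system. *J. Math. Mech.* 18 (1969).

[SS86] Ya. G. Sinai, M. R. Soloveichik. One-dimensional classical massive particle in the ideal gas. *Commun. Math. Phys.* 104 (1986).

[ST86] D. Szász, B. Tóth. Bounds for the limiting variance of the "heavy particle" in $\mathbf R^1$. *Commun. Math. Phys.* 104 (1986).

[ST87] D. Szász, B. Tóth. A dynamical theory of Brownian motion for the Rayleigh gas. *J. Stat. Phys.* 47 (1987).

[Zu99] S. Zuyev. Stopping sets: Gamma-type results and hitting properties. *Adv. Appl. Probab.* 31 (1999).
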